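\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,paralist}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{maincor}[theo]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{obs}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\proj}{\mathsf{proj}}

\begin{document}
\title{Groups of projectivities and finiteness of generalised hexagons with three points per line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every generalised hexagon with three points on each line is finite. By the work of Cohen and Tits, the thick ones are then the three classical examples. This settles the case of Tits' problem on semi-finite polygons that Van Maldeghem singled out in his list of open problems. The result follows from a theorem of von Staudt type: if the special projectivity group of a line of a thick generalised hexagon is sharply $2$-transitive, then every point is on at most nine lines. No finiteness is assumed, and the bound is attained. We also show that a near hexagon with three points per line is finite, of absolutely bounded size, unless some point is within distance $2$ of all others.
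\end{abstract}

\section{Introduction}

Generalised polygons are the spherical buildings of rank $2$. From rank $3$ on, thick irreducible spherical buildings are Moufang and have been classified \cite{Tits:74,Tits:77}. In rank $2$, free constructions rule out a classification, and one asks instead which local conditions force a polygon to be classical. The simplest such condition is that lines are small.

A thick generalised polygon has $s+1$ points on each line and $t+1$ lines through each point, for some cardinal numbers $s,t\geq 2$. In a finite polygon, each of these numbers bounds the other. For hexagons this is the inequality $t\leq s^3$ of Haemers and Roos \cite{Hae-Roo:81}. Its proof uses eigenvalues and says nothing when $t$ is infinite. Tits asked whether there are \emph{semi-finite} polygons, that is, polygons with $s$ finite and $t$ infinite. For quadrangles this was excluded by Cameron \cite{Cam:81} when $s=2$, by Brouwer \cite{Bro:91} and independently Kantor when $s=3$, and by Cherlin \cite{Che:05} when $s=4$.

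We know of no such theorem for hexagons, for any value of $s$. Tits' question is Problem~5 in Appendix~E of Van Maldeghem's book \cite{Mal:98}, where the hexagon with $s=2$ is called ``especially tempting''. Cohen and Tits \cite{Coh-Tits:85} classified the \emph{finite} hexagons with $s=2$. The closest results in the infinite case are due to Bishnoi and De Bruyn. With the help of a computer, they proved finiteness for $s=2$ in the presence of a subhexagon of order $(2,2)$ \cite{Bis-Bru:16}, and for $s\in\{3,4\}$ in the presence of one of the known hexagons of order $(s,s)$ \cite{Bis-Bru:17}. In the present paper we settle the case $s=2$ without further assumptions. This is Theorem~\ref{A}.

Our approach is through groups of projectivities. Knarr \cite{Kna:88} introduced these for generalised polygons. Busch, Schillewaert and Van Maldeghem \cite{BSV} extended them to spherical buildings and determined them for irreducible residues in the simply laced case; see \cite{Bus-Mal:25} for the other types of rank at least $3$. In that work the building is given and the group is computed. Here we go the other way, as von Staudt did for projective planes and as is done for quadrangles in \cite{Bro-Ten-Mal:98}. The special projectivity group of a line is always $2$-transitive. Theorem~\ref{B} states that, in a hexagon, it can only be \emph{sharply} $2$-transitive if $t\leq 8$. For lines with three points this hypothesis is automatic. So we obtain the bound of Haemers and Roos for $s=2$ with no finiteness assumption, and with no eigenvalues.

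The proof combines two objects that are also prominent in \cite{BSV}: triangles of mutually opposite elements, and paths in the geometry opposite a given element. We follow the projection of a moving point onto all lines through a fixed point. For $s=2$ this yields a parity rule, which is a familiar device for geometries with three points per line (compare \cite{Cam:81,Coh-Tits:85}). The new ingredient is a counting identity for triangles, Proposition~\ref{identity}, which is valid for infinite cardinals. It carries a bound from one vertex of a triangle to the other two.

The method also applies to near hexagons. De Bruyn \cite{Bru:03} excluded semi-finite near polygons with three points per line in which any two points at distance $2$ lie in a quad, and \cite{Bis-Bru:16} treats near hexagons that contain a generalised hexagon of order $(2,2)$ isometrically. Theorem~\ref{C} needs neither hypothesis. It shows that infinite near hexagons with three points per line are degenerate in the same way as infinite near quadrangles.

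\section{Preliminaries and main results}

Our reference for generalised polygons is \cite{Mal:98}. All geometries may be infinite, and all counts are counts of cardinal numbers.

\subsection{Near hexagons and generalised hexagons}
We work with point-line geometries in which lines are sets of at least two points and two points lie on at most one line. The \emph{distance} $d(x,y)$ of two points is measured in the collinearity graph, and points at distance $1$ are \emph{neighbours}. The \emph{degree} of a point is the number of lines through it.

A \emph{near hexagon} is such a geometry, connected and of diameter $3$, in which every line $L$ contains a unique point $\proj_L(x)$ nearest to any given point $x$. All other points of $L$ then have distance $d(x,\proj_L(x))+1$ from $x$. Points at distance $3$ are \emph{opposite}. A \emph{geodesic} from $x$ to an opposite point $y$ is a path $x,a,b,y$ in the collinearity graph. We call $xa$, $ab$ and $by$ its \emph{first}, \emph{middle} and \emph{last} line. If $x$ and $y$ are opposite and $\ell$ is a line through $x$, then $\proj_\ell(y)$ is the only point of $\ell$ that is not opposite $y$. In particular, $\ell$ is the first line of some geodesic from $x$ to $y$.

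A \emph{generalised hexagon} is a geometry whose incidence graph has diameter $6$ and girth $12$. It is a near hexagon in which every point has an opposite and two points at distance $2$ have exactly one common neighbour. Hence the geodesics between two opposite points correspond bijectively to their first lines, and also to their last lines. A generalised hexagon is \emph{thick} if every line has at least three points and every point has degree at least three. It then has an \emph{order} $(s,t)$: all lines have $s+1$ points and all points have degree $t+1$.

\subsection{Projectivity groups}\label{projgroups}
Let $\Gamma$ be a thick generalised hexagon. Two lines $L,M$ are \emph{opposite} if every point of $L$ has distance at least $2$ from every point of $M$. Then $\proj_M\colon L\to M$ is a bijection with inverse $\proj_L$, called a \emph{perspectivity}. A composition of an even number of perspectivities is an \emph{even projectivity}. The even projectivities from $L$ to itself form the \emph{special projectivity group} $\Pi^+(L)$.

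Any two lines are connected by an even projectivity, so the permutation group $\Pi^+(L)$ does not depend on $L$. Moreover, $\Pi^+(L)$ is $2$-transitive on $L$; see \cite{Kna:88} and \cite[Section~1.5]{Mal:98}. It is \emph{sharply} $2$-transitive if only the identity fixes two points.

\subsection{Results from the literature}
We shall use the following facts.
\begin{compactenum}[(F1)]
\item If a finite thick generalised hexagon has order $(s,t)$, then $st$ is a square \cite{Fei-Hig:64}.
\item The generalised hexagons of order $(2,2)$ are the split Cayley hexagon $\mathsf{H}(2)$ and its dual. The only one of order $(2,8)$ is the hexagon $\mathsf{T}(2,8)$ of the group ${}^3\mathsf{D}_4(2)$ \cite{Coh-Tits:85}.
\item A generalised quadrangle of order $(2,t)$ has $t\in\{1,2,4\}$ \cite{Cam:81}, and the thick ones are classical \cite{Pay-Tha:84}. A generalised quadrangle of order $(4,t)$ is finite \cite{Che:05}.
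\item In a near hexagon with three points per line, two points at distance $2$ with at least two common neighbours lie in a unique \emph{quad}, that is, a convex subspace which is a generalised quadrangle of some order $(2,t)$ \cite[Proposition~2.5]{Shu-Yan:80}. By (F3), two points at distance $2$ therefore have at most five common neighbours.
\end{compactenum}

\subsection{Main results}

\begin{theo}\label{A}
Every generalised hexagon with three points on each line is finite. If it is thick, then it is isomorphic to $\mathsf{H}(2)$, to the dual of $\mathsf{H}(2)$, or to $\mathsf{T}(2,8)$.
\end{theo}

The thick case is a consequence of the next result, in which $s$ may be finite or infinite.

\begin{theo}\label{B}
Let $\Gamma$ be a thick generalised hexagon of order $(s,t)$. If the special projectivity group of a line is sharply $2$-transitive, then $t\leq 8$.
\end{theo}

The hexagon $\mathsf{T}(2,8)$ shows that this bound is sharp. For near hexagons we prove the following.

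\begin{theo}\label{C}
In a near hexagon with three points on each line, every point that has an opposite has degree at most $2700$. Consequently:
\begin{compactenum}[$(i)$]
\item there are, up to isomorphism, only finitely many such near hexagons in which every point has an opposite, and they are all finite;
\item if all points have the same degree, then the near hexagon is finite.
\end{compactenum}
\end{theo}

The hypothesis in $(i)$ cannot be omitted. Take infinitely many lines of size $3$ through a common point. The direct product of this geometry with a line of size $3$ is an infinite near hexagon.

Finally, Theorem~\ref{A} supplies the missing types $\mathsf{G}_2$ and $\widetilde{\mathsf{G}}_2$ in the following statement.

\begin{maincor}\label{D}
Let $\Delta$ be a thick irreducible building in which some panel lies in exactly three chambers.
\begin{compactenum}[$(i)$]
\item If $\Delta$ is spherical, of crystallographic type and of rank at least $2$, then it is finite and Moufang.
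\item If $\Delta$ is affine of rank at least $3$, then it is locally finite.
\end{compactenum}
\end{maincor}

\section{Triangles of opposite points}

In this section $\Gamma$ is a near hexagon, with lines of any size. We first describe how the projections of a point change when it moves along a line.

\begin{nota}\label{direction}
Let $x$ be a point and let $M$ be a line containing a point opposite $x$. Then $w=\proj_M(x)$ has distance $2$ from $x$. The \emph{direction set} $D_x(M)$ is the set of lines through $x$ that contain a neighbour of $w$. These lines correspond bijectively to the common neighbours of $x$ and $w$. If $y\in M$ is opposite $x$, then $D_x(M)$ is the set of first lines of the geodesics from $x$ to $y$ with last line $M$.

In a generalised hexagon, $D_x(M)$ consists of one line, the \emph{direction} of $M$ at $x$. For $y$ opposite $x$, taking directions is then a bijection from the lines through $y$ to the lines through $x$.
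\end{nota}

\begin{lem}\label{step}
Let $y,y'$ be distinct points of a line $M$, both opposite $x$, and let $\ell$ be a line through $x$. Then $\proj_\ell(y)=\proj_\ell(y')$ if, and only if, $\ell\in D_x(M)$. If $\ell\notin D_x(M)$, then every point of $\ell$ has distance at least $2$ from every point of $M$.
\end{lem}

\begin{proof}
Set $w=\proj_M(x)$. If $u\in\ell$ is a neighbour of $w$, then $u$ is opposite neither $y$ nor $y'$. Hence it is the projection of both.

Now let $\ell\notin D_x(M)$. If $u\in\ell$ and $v\in M$ satisfied $d(u,v)\leq1$, then $d(x,v)\leq 2$. This would force $v=w$ and make $u$ a neighbour of $w$, a contradiction. So the last assertion holds. It follows that every point of $\ell$ has distance $2$ from exactly one point of $M$. In particular $\proj_\ell(y)\neq\proj_\ell(y')$.
\end{proof}

\begin{nota}
A \emph{triangle} is a triple $(x_1,x_2,x_3)$ of mutually opposite points. For $\{i,j,k\}=\{1,2,3\}$, let $T_i$ be the set of lines $\ell$ through $x_i$ with $\proj_\ell(x_j)=\proj_\ell(x_k)$. A geodesic is \emph{far from} a point $x$ if its four points are all opposite $x$. We write $f_i$ for the number of geodesics from $x_j$ to $x_k$ that are far from $x_i$.
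\end{nota}

\begin{obs}\label{ends}
Let $x_j,a,b,x_k$ be a geodesic, with first line $\mu$ and last line $\nu$.
\begin{compactenum}[$(i)$]
\item It is far from $x_i$ if, and only if, $\mu\notin T_j$ and $\nu\notin T_k$.
\item We have both $\mu\in T_j$ and $\nu\in T_k$ if, and only if, the line $ab$ contains a neighbour $c$ of $x_i$. In that case $x_ic\in T_i$.
\end{compactenum}
\end{obs}

\begin{proof}
We have $a=\proj_\mu(x_k)$. So $d(a,x_i)=2$ if $\mu\in T_j$, and $d(a,x_i)=3$ otherwise. The same holds for $b$ and $\nu$, which proves $(i)$. The points $a$ and $b$ both have distance $2$ from $x_i$ precisely when the point $c=\proj_{ab}(x_i)$ is a neighbour of $x_i$. Then $c$ is opposite neither $x_j$ nor $x_k$, so it is the projection of both onto the line $x_ic$.
\end{proof}

We can now prove the identity mentioned in the introduction.

\begin{prop}\label{identity}
Let $(x_1,x_2,x_3)$ be a triangle in a generalised hexagon of order $(s,t)$. Then, for all distinct $i,k\in\{1,2,3\}$,
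\begin{equation}\label{eq:identity}
|T_i|+f_k=|T_k|+f_i.
\end{equation}
Moreover,
\begin{equation}\label{eq:cover}
t+1\leq f_3+|T_1|+|T_2|.
\end{equation}
\end{prop}

\begin{proof}
Recall that the $t+1$ geodesics from $x_1$ to $x_2$ correspond bijectively to their first lines, and also to their last lines. So \eqref{eq:cover} follows from Observation~\ref{ends}$(i)$.

By symmetry it suffices to prove \eqref{eq:identity} for $i=1$ and $k=3$. Let $n$ be the number of lines through $x_2$ that are not in $T_2$. Let $e$ be the number of lines that contain a neighbour of each of $x_1,x_2,x_3$. Every such line is the middle line of exactly one geodesic from $x_1$ to $x_2$. By Observation~\ref{ends}$(ii)$, there are therefore exactly $e$ geodesics from $x_1$ to $x_2$ with first line in $T_1$ and last line in $T_2$.

We count the geodesics from $x_1$ to $x_2$ whose first line is in $T_1$ or whose last line is not in $T_2$. If we sort them by their first line, we find $|T_1|+f_3$, using Observation~\ref{ends}$(i)$. If we sort them by their last line, we find $n+e$. Hence
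\[|T_1|+f_3=n+e.\]
The definitions of $n$ and $e$ are symmetric in $x_1$ and $x_3$. So also $|T_3|+f_1=n+e$.
\end{proof}

No subtraction was needed in this proof, so it holds for infinite cardinals as well.

\section{Sharply $2$-transitive projectivity groups---Proof of Theorem~\ref{B}}\label{proofB}

Throughout this section, $\Gamma$ is a thick generalised hexagon of order $(s,t)$ in which the special projectivity group of a line is sharply $2$-transitive. We may assume $t\geq 8$, and we show that $t=8$.

\subsection{Ratios}
Fix a point $x$, a line $\ell_0$ through $x$ and a point $u_0\in\ell_0\setminus\{x\}$. Let $H$ be the stabiliser of $x$ in $\Pi^+(\ell_0)$. It acts regularly on $\ell_0\setminus\{x\}$, so $H\neq1$.

Let $\ell$ be a line through $x$ and let $y$ be opposite $x$. By Subsection~\ref{projgroups} and our hypothesis, there is a unique even projectivity $g_\ell(y)\colon\ell_0\to\ell$ that fixes $x$ and maps $u_0$ to $\proj_\ell(y)$. For $y,y'$ opposite $x$ we define
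\[\rho_\ell(y,y')=g_\ell(y)^{-1}\circ g_\ell(y')\in H.\]
Then
\begin{equation}\label{eq:cocycle}
\rho_\ell(y,y')\rho_\ell(y',y'')=\rho_\ell(y,y''),
\end{equation}
and
\begin{equation}\label{eq:trivial}
\rho_\ell(y,y')=1\iff\proj_\ell(y)=\proj_\ell(y').
\end{equation}
If $s=2$, then $H$ has order $2$, and $\rho_\ell(y,y')$ simply records whether the two projections agree.

\begin{lem}\label{ratio}
Let $y,y'$ be distinct points of a line $M$, both opposite $x$, and let $\delta$ be the direction of $M$ at $x$. Then $\rho_\delta(y,y')=1$, and $\rho_\ell(y,y')$ has the same value $h(y,y')\neq1$ for all lines $\ell\neq\delta$ through $x$. For given $y$ and $M$, every non-trivial element of $H$ equals $h(y,y')$ for a suitable $y'\in M$.
\end{lem}

\begin{proof}
By Lemma~\ref{step} and \eqref{eq:trivial}, we have $\rho_\ell(y,y')=1$ if, and only if, $\ell=\delta$. Let $\ell,\ell'\neq\delta$ be lines through $x$. By Lemma~\ref{step}, both are opposite $M$. Consider the even projectivity $\theta\colon\ell\to M\to\ell'$. It fixes $x$, and it maps $\proj_\ell(z)$ to $\proj_{\ell'}(z)$ for every $z\in M$. By uniqueness,
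\[\theta\circ g_\ell(y)=g_{\ell'}(y)\quad\text{and}\quad\theta\circ g_\ell(y')=g_{\ell'}(y').\]
Hence $\rho_\ell(y,y')=\rho_{\ell'}(y,y')$.

As $z$ runs through the points of $M$ opposite $x$, the point $\proj_\ell(z)$ runs through $\ell\setminus\{x\}$. So $g_\ell(z)$ runs through all even projectivities $\ell_0\to\ell$ fixing $x$, and $\rho_\ell(y,z)$ runs through $H$.
\end{proof}

\subsection{Far geodesics}
Let $y_0,y_1,y_2,y_3$ be a geodesic far from $x$. Let $\alpha,\beta,\gamma$ be the directions at $x$ of its first, middle and last line, and put $h_i=h(y_{i-1},y_i)$ for $i=1,2,3$. Distinct lines through a point opposite $x$ have distinct directions, so $\alpha\neq\beta\neq\gamma$. By \eqref{eq:cocycle} and Lemma~\ref{ratio}, the value of $\rho_\ell(y_0,y_3)$ is given by the following table.
\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
 &\ell=\alpha&\ell=\beta&\ell=\gamma&\ell\notin\{\alpha,\beta,\gamma\}\\ \hline
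\alpha\neq\gamma& h_2h_3&h_1h_3&h_1h_2&h_1h_2h_3\\
\alpha=\gamma& h_2&h_1h_3&h_2&h_1h_2h_3
\end{array}
\end{equation}

\begin{lem}\label{far}
Let $y,y'$ be opposite points that are joined by a geodesic far from $x$. Then there is a unique $h\in H$ such that the set $Z$ of lines $\ell$ through $x$ with $\rho_\ell(y,y')\neq h$ has at most three elements. Moreover, the following hold.
\begin{compactenum}[$(i)$]
\item For every geodesic from $y$ to $y'$ far from $x$, we have $h=h_1h_2h_3$. If $\alpha\neq\gamma$, then $Z=\{\alpha,\beta,\gamma\}$. If $\alpha=\gamma$, then $Z\subseteq\{\alpha,\beta\}$.
\item If $h=1$ or $|Z|=3$, then at most three geodesics from $y$ to $y'$ are far from $x$.
\end{compactenum}
\end{lem}

\begin{proof}
The element $h$ exists by \eqref{eq:table}, and it is unique because $t+1>6$. Assertion $(i)$ also follows from \eqref{eq:table}, since none of $h_1,h_2,h_3$ is trivial.

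For $(ii)$, consider any geodesic from $y$ to $y'$ far from $x$. We claim that $\alpha\in Z$. This is clear if $\alpha\neq\gamma$. If $\alpha=\gamma$, then $|Z|\leq2$, so our assumption gives $h=1$. Then $\rho_\alpha(y,y')=h_2\neq h$, and the claim follows. A geodesic from $y$ to $y'$ is determined by its first line, and that line is determined by its direction $\alpha$. So there are at most $|Z|\leq 3$ such geodesics.
\end{proof}

\subsection{End of the proof}
Choose opposite points $x$ and $y_0$, and three distinct lines $\alpha,\beta,\gamma$ through $x$. We construct points $y_1,y_2,y_3$ opposite $x$ as follows. Choose $y_1\neq y_0$ on the line through $y_0$ with direction $\alpha$. By Lemma~\ref{ratio}, we can choose $y_2\neq y_1$ on the line through $y_1$ with direction $\beta$ such that $h(y_1,y_2)=h(y_0,y_1)^{-1}$. Finally, choose $y_3\neq y_2$ on the line through $y_2$ with direction $\gamma$.

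The three lines used are distinct. So $d(y_0,y_2)=2$, and the line $y_2y_3$ does not contain the unique common neighbour $y_1$ of $y_0$ and $y_2$. Hence $y_2$ is the point of that line nearest to $y_0$, and $y_3$ is opposite $y_0$. Thus
\[(x_1,x_2,x_3):=(y_0,y_3,x)\]
is a triangle, and $y_0,y_1,y_2,y_3$ is a geodesic far from $x_3$.

Apply Lemma~\ref{far} to $x_1,x_2$, with $x=x_3$. We have $h=h_3\neq1$ and $Z=\{\alpha,\beta,\gamma\}$. By \eqref{eq:trivial}, we have $T_3\subseteq Z$. Together with Lemma~\ref{far}$(ii)$, this gives
\begin{equation}\label{eq:start}
|T_3|\leq3\quad\text{and}\quad 1\leq f_3\leq3.
\end{equation}

We claim that $|T_1|\leq3$. If $f_1=0$, this follows from \eqref{eq:identity} and \eqref{eq:start}. So let $f_1>0$. Then Lemma~\ref{far} applies to $x_2,x_3$, with $x_1$ in the role of $x$. Denote the resulting element and set by $h'$ and $Z'$. Suppose that $h'=1$. Then $f_1\leq3$, and $T_1$ consists of all lines through $x_1$ outside $Z'$. Since $t+1\geq9$, we obtain $|T_1|\geq6$, and so
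\[7\leq|T_1|+f_3=|T_3|+f_1\leq6,\]
a contradiction. Hence $h'\neq1$. Then $T_1\subseteq Z'$, and the claim is proved.

In the same way, $|T_2|\leq3$. Now \eqref{eq:cover} yields
\[t+1\leq f_3+|T_1|+|T_2|\leq9.\]
This completes the proof of Theorem~\ref{B}.\qed

\section{Near hexagons---Proof of Theorem~\ref{C}}

In this section $\Gamma$ is a near hexagon with three points on each line. Geodesics are no longer determined by their first lines, but (F4) limits the ambiguity.

\subsection{Two lemmas}
Let $x,y$ be opposite points. We call a line $\ell$ through $x$ and a line $M$ through $y$ \emph{linked} if some geodesic from $x$ to $y$ has first line $\ell$ and last line $M$. By Notation~\ref{direction}, this is equivalent to $\ell\in D_x(M)$, and also to $M\in D_y(\ell)$.

\begin{lem}\label{linked}
\begin{compactenum}[$(i)$]
\item Every direction set has at least one and at most five elements. Hence, for opposite points $x,y$, every line through one of them is linked to at least one and at most five lines through the other.
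\item Two direction sets at the same point $x$ that share two lines are equal.
\end{compactenum}
\end{lem}

\begin{proof}
Assertion $(i)$ follows from (F4). If $|D_x(M)|\geq2$, then $x$ and $\proj_M(x)$ lie in a quad, and $D_x(M)$ is the set of all lines of that quad through $x$. Two distinct lines through $x$ contain a pair of points at distance $2$. In any quad containing both lines, these points have at least two common neighbours. So by (F4) the two lines lie in at most one quad, and $(ii)$ follows.
\end{proof}

\begin{lem}\label{parity}
Let $(x_1,x_2,x_3)$ be a triangle and let $\{i,j,k\}=\{1,2,3\}$. Suppose that a geodesic from $x_j$ to $x_k$, with lines $M_1,M_2,M_3$, is far from $x_i$. Then $T_i$ is the symmetric difference
\[T_i=D_{x_i}(M_1)\mathbin{\triangle}D_{x_i}(M_2)\mathbin{\triangle}D_{x_i}(M_3).\]
In particular, $|T_i|\leq15$.
\end{lem}

\begin{proof}
Let $\ell$ be a line through $x_i$. A point opposite $x_i$ projects to one of the two points of $\ell\setminus\{x_i\}$. By Lemma~\ref{step}, the projection changes along $M_r$ exactly when $\ell\notin D_{x_i}(M_r)$. So it changes an even number of times along the geodesic if, and only if, $\ell$ lies in an odd number of the three direction sets.
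\end{proof}

\subsection{The bound on the degree}
Suppose that a point $x$ has an opposite and has degree greater than $2700$. By Lemma~\ref{linked}$(i)$, every point opposite $x$ has degree greater than $540$.

\medskip\noindent\emph{Step 1. There is a triangle $(x_1,x_2,x_3)$ with $x_3=x$ such that $|T_3|\leq15$ and $T_3$ is not contained in any direction set at $x$.}

Let $y_0$ be opposite $x$. We choose lines $M_1,M_2,M_3$ one after the other, with $y_{r-1}\in M_r$. We denote by $y_r$ the other point of $M_r$ opposite $x$, and we put $D_r=D_x(M_r)$.

The line $M_1$ is arbitrary. Choose $M_2$ such that $D_2\cap D_1=\varnothing$. By Lemma~\ref{linked}$(i)$, this excludes at most $25$ lines through $y_1$. Then $M_2\neq M_1$, so $d(y_0,y_2)=2$. Pick $\alpha\in D_1$ and $\beta\in D_2$. By Lemma~\ref{linked}$(ii)$, at most one direction set at $x$ contains both $\alpha$ and $\beta$. Call it $D_0$ if it exists, and put $D_0=\varnothing$ otherwise.

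Choose $M_3$ such that $D_3$ is disjoint from $D_0\cup D_1\cup D_2$ and $M_3$ contains no neighbour of $y_0$. This excludes at most $75+5$ lines through $y_2$. Then $y_2=\proj_{M_3}(y_0)$, so $y_3$ is opposite $y_0$. Put $(x_1,x_2,x_3)=(y_0,y_3,x)$. By Lemma~\ref{parity}, we have $T_3=D_1\cup D_2\cup D_3$. A direction set containing $T_3$ would contain $\alpha$ and $\beta$ and hence equal $D_0$. This is impossible, because $D_3$ is non-empty and disjoint from $D_0$.

\medskip
For $i=1,2$, let $A_i$ be the set of lines $M$ through $x_i$ with $D_{x_3}(M)\cap T_3\neq\varnothing$. By Lemma~\ref{linked}$(i)$, we have $|A_i|\leq75$. Call a geodesic from $x_1$ to $x_2$ \emph{generic} if its first line is not in $A_1$ and its last line is not in $A_2$.

\medskip\noindent\emph{Step 2. If a generic geodesic has first line $\mu$ and last line $\nu$, then exactly one of $\mu\in T_1$ and $\nu\in T_2$ holds.}

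Let the geodesic be $x_1,a,b,x_2$. Suppose that neither holds. Then the geodesic is far from $x_3$, by Observation~\ref{ends}$(i)$. The sets $D_{x_3}(\mu)$ and $D_{x_3}(\nu)$ are disjoint from $T_3$. So Lemma~\ref{parity} gives $T_3\subseteq D_{x_3}(ab)$, contradicting Step~1.

Suppose that both hold. By Observation~\ref{ends}$(ii)$, the line $ab$ contains a neighbour $c$ of $x_3$, and $x_3c\in T_3$. The geodesic $x_3,c,a,x_1$ shows that $x_3c\in D_{x_3}(\mu)$. So $\mu\in A_1$, which is again a contradiction.

\medskip\noindent\emph{Step 3. Let $\{i,j\}=\{1,2\}$. If $|T_i|>15$, then $T_j$ contains every line through $x_j$ outside $A_j$.}

Let $\nu\notin A_j$ be a line through $x_j$, and choose a geodesic from $x_j$ to $x_3$ with first line $\nu$. Its last line lies in $D_{x_3}(\nu)$, and hence not in $T_3$. By Lemma~\ref{parity}, the geodesic is not far from $x_i$. So $\nu\in T_j$ by Observation~\ref{ends}$(i)$.

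\medskip\noindent\emph{Step 4. The contradiction.}

At most $75+5\cdot75=450$ lines through $x_1$ belong to $A_1$ or are linked to a member of $A_2$. So more than $90$ lines through $x_1$ are first lines of generic geodesics. By Step~2, each of them belongs to $T_1$ or is linked to a member of $T_2$. Hence $|T_1|+5|T_2|>90$, and so $|T_i|>15$ for some $i\in\{1,2\}$.

Let $j$ be the other index. By Step~3, the set $T_j$ contains all lines through $x_j$ outside $A_j$. In particular $|T_j|>15$. By Step~3 again, $T_i$ contains all lines through $x_i$ outside $A_i$. Thus every generic geodesic has its first line in $T_1$ and its last line in $T_2$. Since generic geodesics exist, this contradicts Step~2. The bound is proved.

\subsection{End of the proof}
If every point has an opposite, then the collinearity graph has diameter $3$ and valency at most $5400$. So the number of points is bounded by an absolute constant, and $(i)$ follows.

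For $(ii)$ we may now assume that some point $x$ has no opposite. As the diameter is $3$, there is a point $y$ with $d(x,y)=2$. No line through $y$ contains a point opposite $x$, so each of these lines contains a common neighbour of $x$ and $y$. By (F4), the degree of $y$ is at most $5$. So all points have degree at most $5$, and $\Gamma$ is finite.\qed

\section{Proofs of Theorem~\ref{A} and Corollary~\ref{D}}

\begin{proof}[Proof of Theorem~\ref{A}]
Every point of a generalised hexagon has an opposite, so finiteness follows from Theorem~\ref{C}$(i)$. Now let the hexagon be thick, of order $(2,t)$. A permutation of three points that fixes two of them is the identity. So Theorem~\ref{B} applies and gives $t\leq8$; this proves finiteness in the thick case independently of Theorem~\ref{C}. By (F1) we have $t\in\{2,8\}$, and (F2) completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
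All rank $2$ residues of $\Delta$ are thick generalised $m$-gons with $m\in\{2,3,4,6\}$, and each of them has an order. So the number $q_i+1$ of chambers through a panel depends only on its cotype $i$. By assumption, some $q_i$ equals $2$.

Let $i$ and $j$ be joined in the Coxeter diagram by an edge with label $m$. If $m=3$, then $q_i=q_j$. If $m=4$ and $q_i=2$, then $q_j\in\{2,4\}$ by (F3). If $m=4$ and $q_i=4$, then $q_j$ is finite, again by (F3). If $m=6$ and $q_i=2$, then $q_j$ is finite by Theorem~\ref{A}.

The diagram is connected. It has at most one edge with label $4$ or $6$, except in type $\widetilde{\mathsf{C}}_n$, where it has two edges with label $4$. Hence all $q_j$ are finite. This proves $(ii)$ and the finiteness in $(i)$.

In rank at least $3$, the Moufang property is a theorem of Tits \cite{Tits:77}. In rank $2$, the building is, up to duality, the projective plane of order $2$, a classical quadrangle by (F3), or a classical hexagon by Theorem~\ref{A}.
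\end{proof}

We end with two remarks on the sharpness and the scope of the results.

\begin{remark}
In $\mathsf{T}(2,8)$, all estimates in the last display of Section~\ref{proofB} are equalities. The nine geodesics from $x_1$ to $x_2$ split into three that are far from $x_3$, three with first line in $T_1$, and three with last line in $T_2$. By contrast, the constant in Theorem~\ref{C} is crude, and we have not tried to optimise it. The dual polar space $\mathsf{DH}(5,4)$ shows that it cannot be lowered below $21$.
\end{remark}

\begin{remark}
We do not know whether the hypothesis of Theorem~\ref{B} forces $s=2$. Our arguments do not decide the case of hexagons with four points per line whose special projectivity group is the full symmetric group, since Lemma~\ref{ratio} then has no counterpart. Nor do they decide the case of octagons with three points per line. There, a geodesic between two vertices of a triangle can fail to be far from the third vertex at its midpoint alone, and the sets $T_i$ do not detect this.
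\end{remark}

\begin{thebibliography}{99}

\bibitem{Bis-Bru:16} A. Bishnoi \& B. De Bruyn, On semi-finite hexagons of order $(2,t)$ containing a subhexagon, \emph{Ann. Comb.} \textbf{20} (2016); arXiv:1503.05865.

\bibitem{Bis-Bru:17} A. Bishnoi \& B. De Bruyn, On generalized hexagons of order $(3,t)$ and $(4,t)$ containing a subhexagon, \emph{European J. Combin.} \textbf{62} (2017); arXiv:1607.01004.

\bibitem{Bro-Ten-Mal:98} L. Brouns, K. Tent \& H. Van Maldeghem, Groups of projectivities of generalized quadrangles, \emph{Geom. Dedicata} \textbf{73} (1998), 165--180.

\bibitem{Bro:91} A. E. Brouwer, A nondegenerate generalized quadrangle with lines of size four is finite, in \emph{Advances in Finite Geometries and Designs}, Oxford University Press, 1991, 47--49.

\bibitem{BSV} S. Busch, J. Schillewaert \& H. Van Maldeghem, Groups of projectivities and Levi subgroups in spherical buildings of simply laced type, arXiv:2407.09226.

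\bibitem{Bus-Mal:25} S. Busch \& H. Van Maldeghem, Groups of projectivities in spherical buildings of non-simply laced type, arXiv:2507.02441.

\bibitem{Cam:81} P. J. Cameron, Orbits of permutation groups on unordered sets, II, \emph{J. London Math. Soc.} (2) \textbf{23} (1981), 249--264.

\bibitem{Che:05} G. Cherlin, Locally finite generalized quadrangles with at most five points per line, \emph{Discrete Math.} \textbf{291} (2005), 73--79.

\bibitem{Coh-Tits:85} A. M. Cohen \& J. Tits, On generalized hexagons and a near octagon whose lines have three points, \emph{European J. Combin.} \textbf{6} (1985), 13--27.

\bibitem{Bru:03} B. De Bruyn, On the finiteness of near polygons with 3 points on every line, \emph{J. Algebraic Combin.} \textbf{18} (2003), 41--46.

\bibitem{Fei-Hig:64} W. Feit \& G. Higman, The nonexistence of certain generalized polygons, \emph{J. Algebra} \textbf{1} (1964), 114--131.

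\bibitem{Hae-Roo:81} W. Haemers \& C. Roos, An inequality for generalized hexagons, \emph{Geom. Dedicata} \textbf{10} (1981), 219--222.

\bibitem{Kna:88} N. Knarr, Projectivities of generalized polygons, \emph{Ars Combin.} \textbf{25B} (1988), 265--275.

\bibitem{Pay-Tha:84} S. E. Payne \& J. A. Thas, \emph{Finite Generalized Quadrangles}, Research Notes in Math. \textbf{110}, Pitman, 1984.

\bibitem{Shu-Yan:80} E. E. Shult \& A. Yanushka, Near $n$-gons and line systems, \emph{Geom. Dedicata} \textbf{9} (1980), 1--72.

\bibitem{Tits:74} J. Tits, \emph{Buildings of Spherical Type and Finite BN-Pairs}, Lecture Notes in Math. \textbf{386}, Springer, 1974.

\bibitem{Tits:77} J. Tits, Endliche Spiegelungsgruppen, die als Weylgruppen auftreten, \emph{Invent. Math.} \textbf{43} (1977), 283--295.

\bibitem{Mal:98} H. Van Maldeghem, \emph{Generalized Polygons}, Monographs in Mathematics \textbf{93}, Birkh\"auser, 1998.

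\end{thebibliography}
\end{document}
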